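\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\begin{center}
{\large\bf Optimal deviation estimates for the spectrum of non-Hermitian random matrices}
\end{center}
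\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{center}
\begin{minipage}{0.83\textwidth}\footnotesize
{\bf Abstract.} We prove tail bounds of optimal order for the logarithm of the characteristic
polynomial of real and complex non-Hermitian matrices whose entries are independent, sub-Gaussian
and have mildly regular densities. The bounds are uniform in the spectral parameter, allow general
means and non-constant variances, and cover all probabilities between $N^{-1}$ and $e^{-cN^2}$.
For every sub-Gaussian law with a bounded density, the circular law holds with probability
$1-e^{-cN^2}$. The proof replaces the usual estimate on the smallest singular value by a comparison
among matrices with a common invariant subspace.
\end{minipage}
\end{center}

\vspace{5mm}

\section{Introduction and main result}

By the circular law \cite{G84,B97,TV10}, the eigenvalues of an $N\times N$ matrix with i.i.d.\ centered
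entries of variance $1/N$ fill the unit disk uniformly as $N\to\infty$. For Gaussian entries the
eigenvalues form a Coulomb gas, and they are extremely rigid: a macroscopic deviation from the
circular law has probability $e^{-cN^2}$ \cite{BZ98,PH98}. Is this rigidity a feature of the
Gaussian law, or does it follow from independence?

For Wigner matrices, Erd\H{o}s and Xu \cite{EX} transferred the Gaussian tail bounds for the largest
eigenvalue to general entries, as long as the probabilities involved are polynomially small.
Green function comparison has since been applied to the spectral radius of non-Hermitian matrices
\cite{CEX24}. Beyond the polynomial range the two models are very different. Hermitian eigenvalues
are Lipschitz functions of the entries, so concentration of measure gives bounds at speed $N^2$
\cite{GZ00}. Non-Hermitian eigenvalues have no such stability. They are studied through
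$\log|\det(H-z)|$, and the proofs of the global and local circular laws
\cite{TV10,BYY14,TV15,AEK18} bound this quantity from below at deterministic points $z$, using the
smallest singular value of $H-z$. Even for Gaussian entries, that singular value is below $e^{-s}$
with probability roughly $e^{-2s}$ or more. Such an argument therefore stops at $e^{-CN}$ for a
macroscopic deviation.

In this paper we go past this barrier. We show that $\log|\det(H-z)|$, averaged over a very small
disk, deviates by $s$ somewhere in the plane with probability at most
$$
C\exp\Big(-\frac{c\,s^2}{\log(eN/s)}\Big),\qquad C\log N\le s\le N .
$$
This is the correct order in the whole range, from typical fluctuations to large deviations at
speed $N^2$.

\bigskip

We begin with the Gaussian facts against which our bounds should be measured. The complex Ginibre
ensemble has i.i.d.\ complex Gaussian entries of variance $1/N$. A disk of radius $r\gg N^{-1/2}$
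in the bulk contains no eigenvalue with probability $\exp(-(\frac14+o(1))N^2r^4)$, see \cite{JLM93}.
The spectral radius is below $1-\epsilon$ with probability $\exp(-(I(\epsilon)+o(1))N^2)$, where
$I(\epsilon)\approx\frac43\epsilon^3$ for small $\epsilon$ \cite{CMV16}. Non-asymptotic concentration
bounds for Coulomb gases are in \cite{CHM18}. All these results use the explicit joint density of the
eigenvalues. We will also need the following lower bound, proved in the Appendix.

\begin{lemma}\label{lem:gin}
Let $H$ be a complex Ginibre matrix. There are universal $c,C>0$ such that for all integers
$2\le k\le N/2$,
\begin{equation}\label{ginlower}
\P\Big(\log|\det H|\ge\tfrac12\log\E|\det H|^2+ck\log\tfrac{eN}{k}-1\Big)
\ge\tfrac14\exp\Big(-Ck^2\log\tfrac{eN}{k}\Big).
\end{equation}
\end{lemma}

For general entries, the local circular laws \cite{BYY14,TV15,AEK18} determine smooth linear
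statistics up to an error $N^{\epsilon}$, with probability $1-N^{-D}$. The leading order of the maximum
of the characteristic polynomial was found in \cite{CL}. Overcrowding estimates are proved in
\cite{N18}, and large deviations of the spectral radius are the subject of the recent preprint
\cite{H26}. Outside the exactly solvable models, we know of no earlier bound with the Gaussian tails
displayed above.

\subsection{Main result}
Let $H$ be a random $N\times N$ matrix with entries in $\F$, where $\F=\R$ ($\beta=1$) or $\F=\C$
($\beta=2$), and let $\lambda_1,\dots,\lambda_N$ be its eigenvalues. The \emph{coordinates} of $H$ are
the real parts and, if $\beta=2$, also the imaginary parts of the variables
$\sqrt N(H_{ij}-\E H_{ij})$. We assume that the coordinates are independent and that each
coordinate $\xi$ has a density $p$ with
\begin{equation}\label{A1}
\|p\|_\infty\le K,\qquad \E e^{\xi^2/K^2}\le2,
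\end{equation}
for some $K\ge2$. The coordinates need not have the same law or the same variance. On the mean we
only assume
\begin{equation}\label{A2}
\|\E H\|_{\HS}^2\le KN .
\end{equation}
For the quantitative results we also require, for some $0<\alpha\le1$,
\begin{equation}\label{A3}
\int_\R|p(x+y)-p(x)|\,\dd x\le K|y|^\alpha,\qquad y\in\R .
\end{equation}
This holds, for instance, for densities of bounded variation such as the uniform density on an
interval. We set
\begin{equation}\label{defLU}
L_\tau(z):=\frac1{\pi\tau^2}\int_{|w-z|\le\tau}\log|\det(H-w)|\,\dd^2w,\qquad
\U(z):=\frac12\log\E|\det(H-z)|^2 .
\end{equation}
Some averaging is necessary, since the determinant vanishes at the eigenvalues.

\begin{theorem}\label{main}
Assume \eqref{A1}--\eqref{A3}. There is $C=C(K,\alpha)$ such that for all integers $1\le k\le N/4$,
\begin{equation}\label{mainbound}
\P\Big(\sup_{z\in\C}\big|L_{k/N}(z)-\U(z)\big|>Ck\log\tfrac{eN}{k}\Big)
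\le5\exp\Big(-k^2\log\tfrac{eN}{k}\Big).
\end{equation}
\end{theorem}

Since $L_\tau(0)\ge\log|\det H|$, Lemma \ref{lem:gin} shows that \eqref{mainbound} is optimal up to
constants for all $1\le k\le cN$.

The function $\U$ depends only on the means and the variances of the entries. If all variances equal
$1/N$, then by Lemma \ref{lem:U} below
\begin{equation}\label{Uformula}
\U(z)=\frac12\max_{w\ge0}\Big\{\log\det\big((\E H-z)(\E H-z)^*+w\big)-Nw\Big\}+O\big(\log(eN)\big).
\end{equation}
The main term is $N$ times the logarithmic potential of the Brown measure of $\E H$ plus a free
circular element \cite{Z21}. If moreover $\E H=0$, we call $H$ \emph{standard}. The main term is then
$N\int\log|z-w|\,\dd\mu_c(w)$, where $\mu_c$ is the uniform law on the unit disk.

\begin{corollary}\label{cor}
Assume \eqref{A1}--\eqref{A3} and let $1\le k\le N/4$. With probability at least
$1-5\exp(-k^2\log\frac{eN}k)$, simultaneously for all $f\in C_c^2(\C)$,
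\begin{equation}\label{locallaw}
\Big|\sum_{j=1}^Nf(\lambda_j)-\frac1{2\pi}\int f\,\Delta\U\,\dd^2z\Big|
\le Ck\log\tfrac{eN}k\,\|\Delta f\|_1+\frac{k^2}{8N}\|\Delta f\|_\infty .
\end{equation}
If $H$ is standard, the deterministic term may be replaced by $N\int f\,\dd\mu_c$, and for
$C\sqrt{\log N/N}\le r\le1$,
\begin{align}
\P\big(\text{some disk of radius $r$ inside the unit disk contains no eigenvalue}\big)
&\le5\exp\Big(-\frac{cN^2r^4}{\log(e/r)}\Big),\label{hole}\\
\P\Big(\max_j|\lambda_j|\le1-r\Big)&\le5\exp\Big(-\frac{cN^2r^4}{\log(e/r)}\Big).\label{radius}
\end{align}
\end{corollary}

For bounded $k$, \eqref{locallaw} is a local law on all scales down to $N^{-1/2}$, with error
$O(\log N)$ in place of $N^\epsilon$. It needs no information on the shape of the limiting density.
At the macroscopic scale we can drop the regularity assumption \eqref{A3}.

\begin{theorem}\label{macro}
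Let $\sqrt NH_{ij}$ be i.i.d.\ copies of a fixed centered random variable of variance one, whose
coordinates are independent and satisfy \eqref{A1}. Let $\mu_H=N^{-1}\sum_j\delta_{\lambda_j}$. For
every neighborhood $\mathcal O$ of $\mu_c$ in the weak topology there is $c>0$ such that, for
large $N$,
\begin{equation}\label{macrobound}
\P(\mu_H\notin\mathcal O)\le e^{-cN^2}.
\end{equation}
If $\mathcal O$ is small enough, this probability is also at least $e^{-CN^2}$.
\end{theorem}

The proof has three steps. First we bound the moments of determinants by exposing the rows one at a
time, as in Girko's method, see \cite{NV14}. We follow the conditional expectation of the squared
determinant, a mixed discriminant as in \cite{MSS15}, and we choose each row according to the rows
already seen. This gives an upper bound on the determinant and a lower bound on a regularized
determinant. Second, we show that the determinant is close to its regularization \emph{at almost all
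of the eigenvalues}. Here we use the incomplete Schur decomposition of \cite{EKS94,E97}, which is also
a main tool in \cite{MO}, together with \'Sniady's idea \cite{S02} of regularizing a determinant by a
small Gaussian matrix. Third, the minimum principle carries the lower bound from the eigenvalues to
the whole plane.

Our results have limits. We do not identify the constants in the exponents. Compared with the Ginibre
ensemble, \eqref{hole} loses a logarithm, and \eqref{radius} loses a further factor $r$, because it
uses only one hole at the boundary. The densities are essential to the second step, and we do not
know whether \eqref{macrobound} holds for random sign matrices.

\medskip

{\it Notation:} The letters $c,C$ denote positive constants that depend only on $K$, unless stated
otherwise, and that may differ between occurrences. We write $D(z,r)$ for the closed disk of radius
$r$ about $z$. For an integer $1\le k\le N/4$ we put
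\begin{equation}\label{tauell}
\tau:=\frac kN,\qquad\ell:=\log\frac{eN}{k},\qquad L:=L_\tau,\qquad\text{so that}\quad
\log(eN)\le k\ell,\quad k^2\ell\le N^2 .
\end{equation}
For a square matrix $M$ and $\eta>0$ the regularized log-determinant is
$$
F_\eta(M):=\tfrac12\log\det(MM^*+\eta^2).
$$

\section{Proof of Theorem \ref{main}}

We first record the form of the averaged field. We have $L(z)=\sum_jg(z-\lambda_j)$, where
$g(z)=\log|z|$ for $|z|\ge\tau$ and $g(z)=\log\tau-\frac12+\frac{|z|^2}{2\tau^2}$ for $|z|\le\tau$.
The function $g$ is $\tau^{-1}$-Lipschitz and satisfies
\begin{equation}\label{g}
g(z)\ge\max\{\log|z|,-\ell\},\qquad\big|g(z)-\log\max\{|z|,\tau\}\big|\le\tfrac12,\qquad
\int\big(g(z)-\log|z|\big)\dd^2z=\frac{\pi\tau^2}4 .
\end{equation}
Note also that a density bounded by $K$ has variance at least $1/(12K^2)$.

\subsection{Moments of determinants}

The following estimate on quadratic forms is proved in the Appendix.

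\begin{lemma}\label{lem:quad}
Let $x\in\F^d$ have independent centered real coordinates satisfying \eqref{A1}, and let $a\in\C^d$.
Let $\Pi$ be an average, with respect to some probability measure, of orthogonal projections in
$\C^d$ of rank at least $j\ge1$. Put
$$
r:=\E\langle x+a,\Pi(x+a)\rangle,\qquad q:=r^{-1}\langle x+a,\Pi(x+a)\rangle .
$$
There are $c_0,C>0$, depending only on $K$, such that
\begin{equation}\label{quad}
\E q^\theta\le(1+C\theta/r)^\theta\quad\text{for all }\theta\ge0,\qquad\qquad
\E q^{-c_0j}\le e^{Cj^2/r}.
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:mom}
Let $0\le m<N$. Let $M$ be the sum of an arbitrary deterministic complex $N\times(N+m)$ matrix and a
centered random matrix over $\F$ whose coordinates are independent and satisfy \eqref{A1}. Then
$\mathcal D:=\det(MM^*)$ satisfies
\begin{align}
\E\big(\mathcal D/\E\mathcal D\big)^{\theta}&\le\exp\Big(C\theta^2\log\frac{eN}\theta\Big),
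\qquad1\le\theta\le N,\label{posmom}\\
\E\big(\mathcal D/\E\mathcal D\big)^{-c_0(m+1)}&\le\exp\Big(C(m+1)^2\log\frac{eN}{m+1}\Big).\label{negmom}
\end{align}
\end{proposition}

\begin{proof}
View the rows of $M$ as vectors $y_1,\dots,y_N\in\C^{N+m}$, so that
$\mathcal D=\|y_1\wedge\dots\wedge y_N\|^2$. This is a non-zero polynomial in the coordinates, hence it is
almost surely positive. We expose the rows one by one, choosing each index as a function of the rows
exposed before. Suppose that the rows in a set $U$ of size $n\ge1$ are still unexposed. Conditionally
on the past they are independent and have their original laws. Let $\Phi$ be the conditional
expectation of $\mathcal D$. For $i\in U$, let $\Phi_i(y)$ be the conditional expectation when in addition
$y_i=y$.

Since $\mathcal D$ is a Hermitian form in each row, $\Phi$ depends on the law of $y_l$, $l\in U$, only through
$\E y_ly_l^*$, and it is linear in this matrix. The same holds for $\Phi_i(y)$ when $l\ne i$. Let
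$\kappa\ge c/N$ be the smallest variance of an entry of $M$. For $l\in U$ write
$$
\E y_ly_l^*=\kappa I+\E'y_l'y_l'^*,
$$
where the auxiliary vectors $y'_l$ have independent Gaussian entries with the same means as $y_l$ and
with variances reduced by $\kappa$. Here $\E'$ denotes expectation over these vectors. For $l\notin U$
put $y_l'=y_l$. For $J\subset U$ let $\omega_J:=\bigwedge_{l\notin J}y_l'$.

If $\omega\neq0$ is a wedge product of $N-j$ vectors, then $\|y\wedge\omega\|^2=\|\omega\|^2\|Py\|^2$,
where $P$ is the projection onto the orthogonal complement of these vectors. It has rank $m+j$.
Summing over an orthonormal basis $(e_b)$ gives $\sum_b\|e_b\wedge\omega\|^2=(m+j)\|\omega\|^2$. We now
expand by linearity and apply this identity once for each factor $\kappa I$. With
$a_j:=\kappa^j(m+j)!/m!$ we obtain
\begin{equation}\label{expand}
\Phi=\sum_{J\subset U}a_{|J|}\,\E'\|\omega_J\|^2,\qquad
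\Phi_i(y)=\sum_{J:\,i\in J\subset U}a_{|J|-1}\,\E'\|y\wedge\omega_J\|^2 .
\end{equation}
Hence $\Phi_i(y)=w_i\langle y,\Pi_iy\rangle$, where $\Pi_i$ is an average of projections of rank at
least $m+1$ and $w_i:=\sum_{J\ni i}a_{|J|-1}\E'\|\omega_J\|^2$. The essential point is that
\begin{equation}\label{budget}
\sum_{i\in U}w_i=\sum_{\emptyset\ne J\subset U}\frac{|J|}{\kappa(m+|J|)}\,a_{|J|}\,\E'\|\omega_J\|^2
\le\frac{n}{\kappa(m+n)}\,\Phi .
\end{equation}

We expose next the first row $i\in U$ for which $w_i$ is smallest. The ratio $q_n:=\Phi_i(y_i)/\Phi$
has conditional mean one. It is of the form considered in Lemma \ref{lem:quad}, with
$x+a=\sqrt Ny_i$, with $j=m+1$, and by \eqref{budget} with
$$
r=\frac{N\Phi}{w_i}\ge N\kappa(m+n)\ge c(m+n).
$$
Since $\mathcal D/\E\mathcal D=\prod_{n=1}^Nq_n$, successive conditioning gives
$$
\E\big(\mathcal D/\E\mathcal D\big)^\theta\le\prod_{n=1}^N\Big(1+\frac{C\theta}n\Big)^\theta,\qquad
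\E\big(\mathcal D/\E\mathcal D\big)^{-c_0(m+1)}\le\exp\Big(\sum_{n=1}^N\frac{C(m+1)^2}{m+n}\Big).
$$
These bounds imply \eqref{posmom} and \eqref{negmom}.
\end{proof}

Take $m=0$ and $U=\{1,\dots,N\}$ in \eqref{expand}, and let $M'$ be the matrix with rows $y_l'$. The sum
of $\|\omega_J\|^2$ over $|J|=j$ is the coefficient of $w^j$ in $\det(M'M'^*+w)$. Therefore
\begin{equation}\label{second}
\E|\det M|^2=\E'\int_0^\infty e^{-w}\det(M'M'^*+\kappa w)\,\dd w .
\end{equation}
If all variances are equal, then $M'=\E M$ and \eqref{second} is a known formula, see e.g.\ \cite{FK07}.

\begin{lemma}\label{lem:U}
Assume \eqref{A1}. The function $\U$ is smooth, subharmonic and $CN$-Lipschitz. It satisfies
$\U(z)\ge\log|\det(\E H-z)|$, and $\U(z)-N\log|z|\to0$ as $z\to\infty$. If all variances equal $1/N$,
then \eqref{Uformula} holds uniformly in $z$.
\end{lemma}

\begin{proof}
The function $\U$ is the logarithm of the norm of a non-vanishing $L^2(\P)$-valued polynomial with
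leading coefficient $\pm1$. This gives smoothness, subharmonicity and the behavior at infinity. The
lower bound follows from $\E\det(H-z)=\det(\E H-z)$.

Apply \eqref{second} to $M=H-z$, for which $M'=H'-z$ with $H'$ independent of $z$. Let $s_i$ be the
singular values of $H'-z$ and let $\Psi:=\prod_i(s_i^2+\kappa w)$. Each $s_i$ is $1$-Lipschitz in $z$, so
$$
|\nabla_z\log\Psi|^2\le\Big(\sum_i\frac{2s_i}{s_i^2+\kappa w}\Big)^2
\le4N\sum_i\frac1{s_i^2+\kappa w}=\frac{4N}\kappa\,\partial_w\log\Psi .
$$
Integration by parts gives $\int e^{-w}\partial_w\Psi\,\dd w\le\int e^{-w}\Psi\,\dd w$. By the
Cauchy--Schwarz inequality, $|\nabla\U|\le\sqrt{N/\kappa}\le CN$.

Finally let all variances equal $1/N$. Write $\det((\E H-z)(\E H-z)^*+w)=\sum_jb_jw^j$, with $b_j\ge0$,
and let $S:=\max_{w\ge0}e^{-Nw}\sum_jb_jw^j$. By \eqref{second},
$$
e^{2\U}=\int_0^\infty Ne^{-Nw}\sum_jb_jw^j\,\dd w=\sum_jj!N^{-j}b_j .
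$$
Restricting the integral to the right of the maximizer gives $e^{2\U}\ge S$. Taking $w=j/N$ and using
Stirling's formula gives $j!N^{-j}b_j\le e\sqrt{N}\,S$ for every $j$. This proves \eqref{Uformula}.
\end{proof}

\subsection{Uniform bounds for the determinant and its regularization}

From now on we assume \eqref{A1} and \eqref{A2}. By the exponential Markov inequality there is
$C_0=C_0(K)\ge K$ such that
\begin{equation}\label{HS}
\P\big(\|H\|_{\HS}^2>C_0N\big)\le e^{-N^2}.
\end{equation}

\begin{lemma}\label{lem:upper}
With probability at least $1-2e^{-k^2\ell}$ we have $\|H\|_{\HS}^2\le C_0N$ and
$$
\log|\det(H-z)|\le L(z)\le\U(z)+Ck\ell\qquad\text{for all }z\in\C .
$$
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{g}. Fix $z$. On $D(z,\tau)$ the function $\U$ varies by at
most $Ck$. Jensen's inequality and \eqref{posmom}, with $m=0$ and $\theta=k$, therefore give
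$\E e^{2k(L(z)-\U(z))}\le e^{Ck^2\ell}$. Hence
$$
\P\big(L(z)>\U(z)+Tk\ell\big)\le e^{-(2T-C)k^2\ell}.
$$
The disk $D(0,4C_0N^2)$ has an $N^{-2}$-net with at most $CN^8\le e^{Ck^2\ell}$ points, and $L-\U$ is
$CN^2$-Lipschitz. For a large constant $T$, a union bound proves the claim on this disk with
probability at least $1-e^{-k^2\ell}$. Outside the disk, if $\|H\|^2_{\HS}\le C_0N$, then by
Lemma \ref{lem:U}
$$
L(z)-\U(z)\le N\log\frac{|z|+1+\sqrt{C_0N}}{|z|-\sqrt{C_0N}}\le C .
$$
We conclude by \eqref{HS} and \eqref{tauell}.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $1\le m\le N/4$, $0<\eta\le1$ and $\ell':=\log\frac{eN}{m\eta}$. With probability at least
$1-e^{-m^2\ell'}-e^{-N^2}$,
$$
F_\eta(H-z)\ge\U(z)-Cm\ell'\qquad\text{for all }|z|\le\sqrt{C_0N/m}.
$$
\end{lemma}

\begin{proof}
Let $G$ be an independent centered $N\times m$ matrix over $\F$ with standard Gaussian coordinates.
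Apply Proposition \ref{prop:mom} to $M=(H-z,\,G)$. We have
$\mathcal D(z)=\det((H-z)(H-z)^*+GG^*)\ge|\det(H-z)|^2$, so $\E\mathcal D(z)\ge e^{2\U(z)}$. By \eqref{negmom} and
Markov's inequality,
\begin{equation}\label{Dlower}
\P\big(\log\mathcal D(z)<2\U(z)-Tm\ell'\big)\le e^{-(c_0T-C)m^2\ell'}.
\end{equation}
With probability at least $1-e^{-N^2}$ we have $\|G\|_{\HS}^2\le CN$. On this event, with
$S:=(H-z)(H-z)^*+\eta^2$,
$$
\mathcal D(z)\le\det(S+GG^*)=\det S\,\det(I_m+G^*S^{-1}G)
\le\det S\,\Big(1+\frac{\|G\|^2_{\HS}}{m\eta^2}\Big)^m\le e^{2F_\eta(H-z)+Cm\ell'}.
$$
The function $F_\eta(H-z)-\U(z)$ is $CN/\eta$-Lipschitz. It remains to apply \eqref{Dlower}, with a large
constant $T$, on an $(\eta m/N)$-net of the disk. Such a net can be chosen with at most $e^{C\ell'}$
points.
\end{proof}

\subsection{Comparison on invariant subspaces}

We now remove the regularization. Let $V\subset\F^N$ be an invariant subspace of $H$ of dimension $2k$.
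In an orthonormal basis whose first $2k$ vectors span $V$, the matrix $H$ becomes
\begin{equation}\label{block}
T=\begin{pmatrix}A&W\\0&B\end{pmatrix},\qquad A\in\F^{2k\times2k}.
\end{equation}
Almost surely the spectrum of $H$ is simple. Then there are at most $\binom N{2k}$ such subspaces, and
for each of them the quantity
$$
\mathcal X_\eta(H,V):=\sum_{\lambda\in\spec A}\Big(F_\eta(B-\lambda)-\log|\det(B-\lambda)|\Big)
$$
is finite and independent of the chosen basis. Let $\gamma_b$ be the density of $\mathcal N(0,b^2)$.

\begin{theorem}\label{comparison}
Let $0<b\le1$ be such that the density $p$ of each coordinate satisfies
\begin{equation}\label{bcond}
\|p-p*\gamma_b\|_1\le\tau^8,
\end{equation}
and put $\eta:=b\tau^{3/2}$. With probability at least $1-e^{-k^2\ell}$, every invariant subspace
$V\subset\F^N$ of dimension $2k$ satisfies $\mathcal X_\eta(H,V)\le Ck^2\ell$. The constant does not
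depend on $b$.
\end{theorem}

\begin{remark}\normalfont
At a deterministic point, a determinant that is too small by a factor $e^{-s}$ costs only $e^{-O(s)}$.
At the eigenvalues of $A$ these costs multiply, because the Jacobian of \eqref{block} is the product of
the $2k$ factors $|\det(B-\lambda)|^\beta$. A deficit $s$ at $2k$ eigenvalues thus costs
$e^{-2\beta ks}$. We never have to compute the integral over $V$, since the same integral also counts
the invariant subspaces.
\end{remark}

\begin{proof}
\emph{Step 1: Smoothing the law.} Write $p_b=p*\gamma_b$ and replace the density of each coordinate by
$$
\wt p:=(1-\tau^2)p_b+\tau^2\gamma_K .
$$
We use $p\le p_b+(p-p_b)_+$, then $(p-p_b)_+\le p\le K$ and the Cauchy--Schwarz inequality. This gives
$$
\int\frac{p^2}{\wt p}\le\frac1{1-\tau^2}+\frac1{\tau^2}\int\frac{p\,(p-p_b)_+}{\gamma_K}
\le\frac1{1-\tau^2}+\frac K{\tau^2}\,\|p-p_b\|_1^{1/2}\Big(\int\frac p{\gamma_K^2}\Big)^{1/2}
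\le1+C\tau^2,
$$
by \eqref{A1} and \eqref{bcond}. Let $\wt\P$ be the resulting law of $H$, with the same deterministic
part $\E H$. There are $\beta N^2$ coordinates, so for every event $\mathcal B$,
\begin{equation}\label{change}
\P(\mathcal B)\le(1+C\tau^2)^{\beta N^2/2}\,\wt\P(\mathcal B)^{1/2}\le e^{Ck^2}\,\wt\P(\mathcal B)^{1/2}.
\end{equation}
The density $\wt p$ is the convolution of $\gamma_b$ with a probability measure. Thus
$e^{x^2/2b^2}\wt p(x)$ is a Laplace transform, and $(\log\wt p)''\ge-b^{-2}$. The density $\rho$ of
$\wt\P$ on $\F^{N\times N}$ therefore satisfies
\begin{equation}\label{semiconvex}
\nabla^2\log\rho\ge-Nb^{-2}
\end{equation}
with respect to the real Hilbert--Schmidt inner product.

\smallskip
\emph{Step 2: The Jacobian.} Let $V_0$ be the span of the first $2k$ basis vectors and let $\dd Q$ be the
Haar measure on the orthogonal or unitary group. For every measurable function $\Xi\ge0$ of a matrix
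and an invariant subspace of dimension $2k$,
\begin{equation}\label{schur}
\int\sum_V\Xi(H,V)\,\dd H=c_{N,k}\iint\Xi(QTQ^*,QV_0)\,\mathcal J(A,B)\,\dd T\,\dd Q,\qquad
\mathcal J(A,B):=\prod_{\lambda\in\spec A}|\det(B-\lambda)|^\beta .
\end{equation}
Here $\dd T=\dd A\,\dd W\,\dd B$ and $c_{N,k}$ is a normalizing constant. This is the area formula for the
map $(H,V)\mapsto H$, defined on the vector bundle $\{(H,V):HV\subset V\}$ over the Grassmannian. By
invariance it suffices to compute the Jacobian at $(T,V_0)$. The fiber is mapped isometrically onto the
block upper triangular matrices. Moving $V_0$ in the direction $Z\in\F^{(N-2k)\times2k}$ changes the lower
left block by $ZA-BZ$. The real determinant of $Z\mapsto ZA-BZ$ has modulus $\mathcal J(A,B)$, which proves
\eqref{schur}. The choice $\Xi(H,V)=\rho(H)$ gives
\begin{equation}\label{count}
c_{N,k}\iint\rho(QTQ^*)\,\mathcal J(A,B)\,\dd T\,\dd Q\le\binom N{2k}\le e^{2k\ell}.
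\end{equation}

\smallskip
\emph{Step 3: Perturbing the block $B$.} Let $n=N-2k$ and $\sigma=b\tau$. Let $G$ be an $n\times n$ Ginibre
matrix over $\F$ with entries of variance $1/n$, and let $T_G$ be the matrix $T$ with $B$ replaced by
$B+\sigma G$. Lebesgue measure is translation invariant, so the integrand in \eqref{count} may be replaced
by $\E_G[\rho(QT_GQ^*)\mathcal J(A,B+\sigma G)]$. By Jensen's inequality this is at least
\begin{equation}\label{jensen}
\exp\Big(\E_G\log\rho(QT_GQ^*)+\beta\sum_{\lambda\in\spec A}\E_G\log|\det(B-\lambda+\sigma G)|\Big).
\end{equation}
Since $G$ is centered and $\E\|G\|_{\HS}^2\le N$, \eqref{semiconvex} gives
$$
\E_G\log\rho(QT_GQ^*)\ge\log\rho(QTQ^*)-\frac{N^2\sigma^2}{2b^2}=\log\rho(QTQ^*)-\frac{k^2}2 .
$$
For the second term we apply \eqref{negmom}, in dimension $n$ and with $m=0$, to
$\sigma^{-1}(B-\lambda)+G$. By Jensen's inequality it yields $\E\log\mathcal D\ge\log\E\mathcal D-C\log(eN)$. Moreover,
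restricting the integral in \eqref{second} to $w\ge k$ and using $\sigma^2k/n\ge\eta^2$, we get
$$
\E_G|\det(B-\lambda+\sigma G)|^2\ge e^{-k}e^{2F_\eta(B-\lambda)}.
$$
Hence $\E_G\log|\det(B-\lambda+\sigma G)|\ge F_\eta(B-\lambda)-Ck\ell$. For almost every $T$, the expression
\eqref{jensen} is therefore at least
$$
e^{-Ck^2\ell}\,\rho(QTQ^*)\,\mathcal J(A,B)\,e^{\beta\mathcal X_\eta(T,V_0)} .
$$
We insert this into \eqref{count} and use \eqref{schur} once more, obtaining
$$
\wt\E\sum_Ve^{\beta\mathcal X_\eta(H,V)}\le e^{Ck^2\ell}.
$$
Markov's inequality and \eqref{change} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We prove a statement with two free parameters, which also gives Theorem \ref{macro}.

\begin{proposition}\label{prop:gen}
Assume \eqref{A1} and \eqref{A2}. Let $1\le m\le k\le N/4$ and let $0<b\le1$ satisfy \eqref{bcond}. Put
$\eta=b\tau^{3/2}$, $\ell'=\log\frac{eN}{m\eta}$ and $s=k\ell+m\ell'$. Then
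$$
\P\Big(\sup_{z\in\C}|L(z)-\U(z)|>Cs\Big)\le4e^{-k^2\ell}+e^{-m^2\ell'}.
$$
\end{proposition}

\begin{proof}
We work on the event that the spectrum is simple and the conclusions of Lemmas \ref{lem:upper} and
\ref{lem:lower} and of Theorem \ref{comparison} hold. It has the required probability, and only the lower
bound on $L-\U$ remains to be shown. Let $R:=\sqrt{C_0N/k}$. Schur's inequality gives
\begin{equation}\label{schurineq}
\sum_j|\lambda_j|^2\le\|H\|_{\HS}^2\le kR^2 .
\end{equation}

\smallskip
\emph{Step 1: The bound holds at most eigenvalues.} For a large constant $C_1$, we claim that the set
$$
\mathcal S:=\big\{\lambda\in\spec H:\ |\lambda|\le R,\ L(\lambda)<\U(\lambda)-C_1s\big\}
$$
has fewer than $2k$ elements. Suppose not, and choose $\Lambda\subset\mathcal S$ of size $2k$. If $\beta=1$,
then $\mathcal S$ is invariant under complex conjugation, and we choose $\Lambda$ invariant too, by taking
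conjugate pairs first. Then there is an invariant subspace $V\subset\F^N$ with $\spec A=\Lambda$ in
\eqref{block}. For $\lambda\in\Lambda$, \eqref{g} gives
\begin{equation}\label{s1}
\log|\det(B-\lambda)|\le\sum_{\lambda_j\notin\Lambda}g(\lambda-\lambda_j)\le L(\lambda)+2k\ell
\le\U(\lambda)-(C_1-2)s .
\end{equation}
On the other hand, $(B-\lambda)(B-\lambda)^*$ is the lower right block of $(T-\lambda)(T-\lambda)^*$. The upper
left block has trace at most $\|H-\lambda\|^2_{\HS}\le CN^2/k$. By Fischer's inequality, the inequality of
arithmetic and geometric means, and Lemma \ref{lem:lower},
\begin{equation}\label{s2}
F_\eta(B-\lambda)\ge F_\eta(H-\lambda)-k\log\Big(1+\frac{CN^2}{k^2}\Big)\ge\U(\lambda)-Cs .
\end{equation}
By \eqref{s1} and \eqref{s2}, $\mathcal X_\eta(H,V)\ge2k(C_1-C)s$. For large $C_1$ this contradicts Theorem
\ref{comparison}, and the claim follows.

Call an eigenvalue \emph{good} if it lies in $D(0,R)\setminus\mathcal S$, and \emph{bad} otherwise. By the
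claim and \eqref{schurineq}, there are at most $3k<N$ bad eigenvalues.

\smallskip
\emph{Step 2: The bound holds near good eigenvalues.} Let $\lambda$ be good. By Lemma \ref{lem:upper} and the
Lipschitz bound on $\U$, there is a constant $C_2$ such that the superharmonic function
$$
u(w):=\U(\lambda)+C_2s-\log|\det(H-w)|
$$
is non-negative on $D(\lambda,2\tau)$. Write $[u]_{z,t}$ for its average over $D(z,t)$. For
$z\in D(\lambda,\tau)$, positivity and then superharmonicity give
$$
[u]_{z,\tau}\le4[u]_{\lambda,2\tau}\le4[u]_{\lambda,\tau}=4\big(\U(\lambda)+C_2s-L(\lambda)\big)\le4(C_1+C_2)s .
$$
Since $|\U(z)-\U(\lambda)|\le Ck$, we conclude that $L\ge\U-Cs$ on the union $\Omega$ of the disks
$D(\lambda,\tau)$ over all good $\lambda$.

\smallskip
\emph{Step 3: The minimum principle.} Fix a good eigenvalue $\lambda_*$. Let $\wt L$ be obtained from
$L=\sum_jg(\cdot-\lambda_j)$ by replacing every bad eigenvalue with $\lambda_*$. By \eqref{g} and
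\eqref{schurineq}, on the whole plane
$$
|\wt L-L|\le\sum_{\lambda\text{ bad}}\Big(1+\log\Big(1+\frac{|\lambda-\lambda_*|}\tau\Big)\Big)
\le\sum_{\lambda\text{ bad}}\Big(C\ell+\frac{|\lambda|^2}{R^2}\Big)\le Ck\ell .
$$
Hence $\wt L-\U\ge-Cs$ on $\Omega$. Outside $\Omega$ the function $\wt L$ is harmonic, so $\wt L-\U$ is
superharmonic there. It is continuous on $\C$ and tends to zero at infinity, by Lemma \ref{lem:U}. The
minimum principle gives $\wt L-\U\ge-Cs$ on $\C$, and therefore $L-\U\ge-Cs$ on $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{A3} we have $\|p-p*\gamma_b\|_1\le Kb^\alpha$, so \eqref{bcond} holds for $b=(\tau^8/K)^{1/\alpha}$.
Take $m=k$ in Proposition \ref{prop:gen}. Then $\ell\le\ell'\le C(K,\alpha)\ell$, and \eqref{mainbound} follows.
\end{proof}

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{macro}}

\begin{proof}[Proof of Corollary \ref{cor}]
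In this proof the constants may also depend on $\alpha$. We have
$\sum_jf(\lambda_j)=\frac1{2\pi}\int\Delta f(z)\log|\det(H-z)|\,\dd^2z$. By \eqref{g}, the function
$L-\log|\det(H-\cdot)|$ is non-negative and has integral $\pi N\tau^2/4$. Thus, deterministically,
\begin{equation}\label{det}
\Big|\sum_jf(\lambda_j)-\frac1{2\pi}\int\U\,\Delta f\,\dd^2z\Big|
\le\frac{\|\Delta f\|_1}{2\pi}\,\sup_{\C}|L-\U|+\frac{N\tau^2}8\|\Delta f\|_\infty .
\end{equation}
Together with Theorem \ref{main} this proves \eqref{locallaw}. If $H$ is standard, then by \eqref{Uformula}
we may replace the deterministic term by $N\int f\,\dd\mu_c$, at the cost
$C\log(eN)\|\Delta f\|_1\le Ck\ell\|\Delta f\|_1$.

For \eqref{hole}, fix a smooth $\phi\ge0$, not identically zero, supported in the open unit disk. If
$D(z_0,r)\subset D(0,1)$ has no eigenvalue in its interior, then \eqref{locallaw} for
$f=\phi((\cdot-z_0)/r)$ gives
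$$
Nr^2\le C\Big(k\ell+\frac{k^2}{Nr^2}\Big).
$$
Take $k=\lfloor c_1Nr^2/\log(e/r)\rfloor$. The lower bound on $r$ ensures that $k\ge1$, and we have
$\log(e/r)\le\ell\le C\log(e/r)+\log(1/c_1)$. For small $c_1$ the last display is therefore false. Since
$k^2\ell\ge cN^2r^4/\log(e/r)$, this proves \eqref{hole}. On the event in \eqref{radius} there is such a disk
of radius $r/2$, so \eqref{radius} follows as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{macro}]
Fix a small $t>0$ and let $k=\lfloor tN\rfloor$. Since $p*\gamma_b\to p$ in $L^1$ as $b\to0$, condition
\eqref{bcond} holds for large $N$ with some $b$ independent of $N$. Then $\eta$ is bounded below. Next fix
$0<t'<t$ so small that $m=\lfloor t'N\rfloor$ satisfies $m\ell'\le k$. By Proposition \ref{prop:gen},
\eqref{det} and \eqref{Uformula}, with probability at least $1-5e^{-m^2}$ we have
$$
\Big|\int f\,\dd(\mu_H-\mu_c)\Big|\le Ct\log(e/t)\,\|\Delta f\|_1+t^2\|\Delta f\|_\infty
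\qquad\text{for all }f\in C_c^2(\C).
$$
These test functions generate the weak topology on probability measures. For small enough $t$ the
last bound therefore forces $\mu_H\in\mathcal O$, which proves \eqref{macrobound}.

For the lower bound, choose a subset of $\F$ of diameter at most $1/10$ which contains $\sqrt NH_{11}$ with
positive probability. With probability $e^{-CN^2}$ it contains all the $\sqrt NH_{ij}$. Then
$\|H\|\le C\sqrt N$, and $H$ is the sum of a matrix of rank at most one and a matrix of squared
Hilbert--Schmidt norm at most $N/100$. Order the eigenvalues by decreasing modulus and let
$j=\lceil N/2\rceil$. Weyl's inequalities give
$$
|\lambda_{j+1}|^{j+1}\le C\sqrt N\Big(\frac N{100j}\Big)^{j/2}.
$$
Hence $\mu_H(D(0,\frac12))\ge\frac25$ for large $N$, whereas $\mu_c(D(0,\frac12))=\frac14$.
\end{proof}

\section{Appendix: Proofs of Lemmas \ref{lem:gin} and \ref{lem:quad}}

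\begin{proof}[Proof of Lemma \ref{lem:gin}]
By Gram--Schmidt orthogonalization, $N^N|\det H|^2$ is a product of independent Gamma variables with
parameters $1,\dots,N$. So $Y:=|\det H|^2/\E|\det H|^2$ satisfies
$$
\log\E Y^j=\sum_{n=1}^N\sum_{i=0}^{j-1}\log\Big(1+\frac in\Big).
$$
Each term lies between $i/(n+j)$ and $\log(1+j/n)$. For $2\le j\le N$ the sum is thus comparable to
$j^2\log(eN/j)$. The Paley--Zygmund inequality
$\P(Y^k\ge\frac12\E Y^k)\ge\frac14(\E Y^k)^2/\E Y^{2k}$ now gives \eqref{ginlower}.
\end{proof}

For Lemma \ref{lem:quad} we use two results from papers of Rudelson and Vershynin. Let $x$ be a real random
vector with independent centered coordinates satisfying \eqref{A1}. The Hanson--Wright inequality
\cite[Theorem 1.1]{RV13} states that for every real matrix $S$ and $t\ge0$,
\begin{equation}\label{HW}
\P\big(|\langle x,Sx\rangle-\E\langle x,Sx\rangle|>t\big)
\le2\exp\Big(-c\min\Big\{\frac{t^2}{\|S\|_{\HS}^2},\frac t{\|S\|}\Big\}\Big).
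\end{equation}
By \cite[Theorem 1.1]{RV15}, the orthogonal projection of $x$ onto any real subspace of dimension $j$ has a
density bounded by $(CK)^j$, with $C$ universal.

\begin{proof}[Proof of Lemma \ref{lem:quad}]
We have $r\ge\langle a,\Pi a\rangle+c\Tr\Pi$. Since $0\le\Pi\le1$, this gives $r\ge cj$,
$\|\Pi\|_{\HS}^2\le Cr$ and $\|\Pi a\|^2\le r$. Write
$$
r(q-1)=\langle x,\Pi x\rangle-\E\langle x,\Pi x\rangle+2\Re\langle\Pi a,x\rangle .
$$
We apply \eqref{HW} to the real coordinates of $x$, and the sub-Gaussian tail bound to the linear term. This
gives $\P(|q-1|>t)\le4e^{-cr\min\{t,t^2\}}$. Integrating this tail, we find $c_1>0$ such that
\begin{equation}\label{taylor}
\E\big[(q-1)^2e^{\theta|q-1|}\big]\le\frac Cr\,e^{C\theta^2/r},\qquad0\le\theta\le c_1r .
\end{equation}

Let $0\le\theta\le c_1r$. Since $\E q=1$, Taylor's formula and \eqref{taylor} give
$\E q^\theta\le\E e^{\theta(q-1)}\le e^{C\theta^2/r}$. For $\theta>c_1r$ we use
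$q^\theta\le(\theta/c_1r)^\theta e^{c_1rq}$ and $\E e^{c_1rq}\le e^{Cr}\le C^\theta$. The two cases together prove
the first bound in \eqref{quad}.

For the second bound, let $P$ be an orthogonal projection of rank at least $j$. The real linear map
$x\mapsto Px$ on $\F^d$ has at least $j$ singular values not smaller than $2^{-1/2}$. This is clear for
$\F=\C$, and for $\F=\R$ it follows from $\frac12(P+\overline P)\ge\frac12P$. Hence
$\|P(x+a)\|\ge2^{-1/2}\|P'x-a'\|$ for a real orthogonal projection $P'$ of rank $j$ and a deterministic
vector $a'$. The density bound gives $\P(\|P(x+a)\|\le t\sqrt j)\le(Ct)^j$ for all $t>0$. Thus
$\E\|P(x+a)\|^{-4\theta}\le2(C/j)^{2\theta}$ for $0\le\theta\le j/8$, and by Jensen's inequality
$$
\E q^{-2\theta}\le2(Cr/j)^{2\theta}.
$$
Take $\theta=c_0j$, so that $\theta\log(Cr/j)\le Cc_0r$. If $c_0$ is small, the Cauchy--Schwarz inequality gives
\begin{equation}\label{smallq}
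\E\big[q^{-\theta}\mathbf 1_{q<1/2}\big]\le C(Cr/j)^\theta e^{-cr}\le Ce^{-cr/2}\le\frac Cr .
\end{equation}
By Taylor's formula,
$$
q^{-\theta}\mathbf 1_{q\ge1/2}\le1-\theta(q-1)+2\theta(\theta+1)(q-1)^2e^{2\theta|q-1|}.
$$
For small $c_0$ we have $2\theta\le c_1r$. By \eqref{taylor} and \eqref{smallq} we conclude that
$$
\E q^{-\theta}\le1+\frac{Cj^2}r\,e^{Cj^2/r}\le e^{C'j^2/r}.\qedhere
$$
\end{proof}

\end{document}
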